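\documentclass{article}
\usepackage{amsmath,amssymb}
\newenvironment{proof}{\noindent{\bf Proof}}{\hfill$\square$\vspace{0.4cm}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cA}{{\cal A}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\step}[1]{\smallskip{\bf Step #1.}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{On the stability of the ordered phases\\ of the stochastic Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the Glauber dynamics of the $q$-state Potts model on $\zz^d$
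at low temperature, for all $d\geq2$ and $q\geq2$. Started from a constant
configuration, or from a strongly biased random one, it converges to the
corresponding pure phase faster than any power of time. To our knowledge this
was open for $q\geq3$ even from a constant configuration, and for the Ising
model in dimension $d\geq3$ from a biased product measure. The proof uses no
monotonicity. We deduce that on a torus of side $N$, the dynamics started from a
random constant configuration reaches equilibrium in time $N^{o(1)}$.
\end{abstract}

\section{Notation and main results}

Fix integers $d\geq2$, $q\geq2$ and an inverse temperature $\beta$. A
configuration is a map $\eta:\zz^d\to\zz_q$. For an edge $e=\{x,x+e_i\}$, put
$\nabla\eta(e)=\eta(x+e_i)-\eta(x)$. The edge is {\it broken} if
$\nabla\eta(e)\neq0$. Let $E(\eta)$ be the set of broken edges and $|\eta|$ its
cardinality. For $g$ finitely supported, $\Delta(\eta,g)$ is the change in the
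number of broken edges when $\eta$ is replaced by $\eta+g$.

Each site carries a Poisson process of {\it marks} with rate $1$, and each mark
carries a uniform variable. All of these are independent. At a mark at $x$, we
use its variable to draw $j\in\zz_q$ with probability proportional to
$e^{-\beta\Delta(\eta,j\one_x)}$, and we replace $\eta$ by $\eta+j\one_x$. This
is the heat-bath Glauber dynamics of the Potts model, and $P_t$ is its semigroup.
The increment $j$ depends on $\eta$ only through $\nabla\eta$ on the edges at
$x$. Hence the gradient evolves autonomously.

Let $\mu$ be the limit of the Potts measures in boxes with boundary colour $0$.
For $\beta$ large, $\mu$ and its images under shifts of the colours are $q$
distinct reversible measures. The question is which initial conditions lead to
$\mu$.

We identify an edge with its midpoint, measure distances in the supremum norm,
and write $B_l=[-l,l]^d$. Two edges {\it touch} if their distance is at most $1$.
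A {\it contour} is a nonzero, finitely supported $\gamma:\zz^d\to\zz_q$ such that
$E(\gamma)$ is connected for this relation. Its {\it size} is $|\gamma|$, and
distances to $\gamma$ are distances to $E(\gamma)$. Two contours are
{\it compatible} if they do not touch. If $\eta$ is a locally finite sum of
pairwise compatible contours, this decomposition is unique, and we write
$\gamma\in\eta$ for its terms.

\begin{defin}
Let $a\in(0,1]$. A random configuration $\sigma$ is {\rm $a$-sparse} if it is
a.s.\ a locally finite sum of compatible contours and if, for all distinct
contours $\gamma_1,\dots,\gamma_k$,
$$P[\gamma_1,\dots,\gamma_k\in\sigma]\leq e^{-a\beta(|\gamma_1|+\dots+|\gamma_k|)}.$$
\end{defin}

For $\beta$ large this covers $\sigma\equiv0$, the phase $\mu$ at any inverse
temperature $\beta'\geq a\beta$, and i.i.d.\ spins with
$P[\sigma(x)\neq0]\leq e^{-3da\beta}$. In the last case, a broken edge has a
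nonzero endpoint, so $k$ given edges are all broken with probability at most
$2^ke^{-3a\beta k/2}$. Thus $\sigma$ is a constant plus a locally finite sum of
contours. The constant is deterministic by ergodicity, and it is $0$ because
$\sigma$ and the sum both vanish at the origin with probability above $1/2$.

Set $\delta=1/(30d)$ and $\varepsilon(t)=\exp(-(\log t)^{1+\delta})$.

\begin{theo}\label{main}
For every $a\in(0,1]$ there are $\beta_0$ and $C$, depending only on $a,d,q$,
such that the following holds for $\beta\geq\beta_0$, $t\geq2$ and $l\geq0$.

(a) Let $\sigma$ be $a$-sparse and let $\omega\sim\mu$, with $\sigma$, $\omega$
and the marks independent. The processes $\sigma_t$ and $\omega_t$, started from
$\sigma$ and $\omega$ and driven by the same marks, satisfy for all $x$
$$P[\sigma_t(x)\neq\omega_t(x)]\leq C\varepsilon(t).$$
In particular the law of $\sigma_t$ converges to $\mu$, and on $B_l$ their total
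variation distance is at most $C(1+l)^d\varepsilon(t)$.

(b) If $\varphi$ has values in $[0,1]$ and depends only on the spins in $B_l$,
then $\Var_\mu(P_t\varphi)\leq C(1+l)^d\varepsilon(t)$.

(c) The phase $\mu$ can be built from the past. Start from the constant $0$ at
time $-n$, using the same marks for all $n$. As $n\to\infty$, each spin at time
$0$ is a.s.\ eventually constant, and the limit has law $\mu$.
\end{theo}

A few remarks are in order. The difficulty is that the other phases have the same
free energy as $\mu$. The initial condition has a positive density of excess free
energy, while a droplet of another colour only costs its surface. One has to show
that this excess is dissipated before it can build larger and larger droplets.
The theorem also has limits. We do not reach every $\beta>\beta_c$, and the
required bias depends on $\beta$. The rate $\varepsilon(t)$ is far from the
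exponential or stretched exponential rates predicted in \cite{hf}.

For the Ising model ($q=2$), convergence from the constant configuration follows
from monotonicity. Convergence from a biased product measure is an old problem,
see the open problems of \cite[Chapter IV]{lig}. For a strong bias, it was solved
at zero temperature by Fontes, Schonmann and Sidoravicius \cite{fss}, on trees by
Caputo and Martinelli \cite{cm}, and on random regular graphs, also for the Potts
model, by Gheissari, Sly and Sohn \cite{gss}. The closest result is that of
Gheissari and Sly \cite{gs}. They treat $q=d=2$ for all $\beta>\beta_c$, with a
bias independent of $\beta$, which is stronger than our result in that case.
They rely on monotonicity and on the planar mixing bound of \cite{lmst}. For
$d\geq3$, the bounds we know of, such as \cite{sug}, are exponential in a power
of the side of the box, and are too weak for this purpose.

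For $q\geq3$ there is no monotonicity, and we know of no earlier proof that the
process on $\zz^d$ started from a constant converges to its phase. The
low-temperature phases can be sampled efficiently by other means, such as contour
expansions \cite{hpr}. Large block updates were used in a related setting in
\cite{bgl}. For single-site dynamics on the torus started from a random constant,
Gheissari and Sinclair \cite{gsi} treat $q=2$ and all $\beta>\beta_c$, in time
$N^{o(1)}$ if $d=2$ and in quasi-polynomial time if $d\geq3$. At low temperature
we obtain $N^{o(1)}$ for all $q$ and $d$.

Our coupling in Section \ref{coup} is in the spirit of the work of Bressaud and Fournier \cite{bf} on an
avalanche process, which is not monotone either. They dominate it by a Bernoulli
process, drive all initial conditions with the same marks, and look backward in
time. Vacant sites transmit no information, so the present is decided inside a
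space-time contour, whose size is estimated on a stationary process. Here
unbroken edges play the role of vacant sites. As in \cite{bf}, the Bernoulli
comparison is not sufficient by itself, and a further mechanism must be found to
make contours shrink. Indeed, the comparison only shows that a contour of size
$n$ disappears in time $e^{Cn}$. Our main estimate improves this to
$e^{Cn^\alpha}$ with $\alpha<1$, by deleting a slab of the contour and
translating the rest.

Several other ideas are borrowed. The birth and death process of contours is due
to Fern\'andez, Ferrari and Garcia \cite{ffg}. We use canonical paths as in
\cite{mar}, a decomposition in the style of \cite{jstv}, and a weak Poincar\'e
inequality \cite{rw}. Translating parts of an interface goes back to \cite{dob}.
The removal of defects scale by scale follows \cite{gacs,fss,gs}, and the
principle that fast enough disappearance of droplets yields phase ordering
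appears in \cite{fss,gs}.

In Section \ref{ber} we compare the contours with a Bernoulli process. In Section
\ref{coup} we show that a finite perturbation of the stationary process dies out,
provided the latter decorrelates fast enough. This decorrelation is proved in
Section \ref{shrink}. We conclude the proof in Section \ref{concl}, and treat the
torus in Section \ref{torus}.

\section{Comparison with a Bernoulli process}\label{ber}

From now on, $c$ and $C$ are positive constants depending only on $d$ and $q$,
and also on $a$ in Sections \ref{concl} and \ref{torus}. They never depend on
$\beta$, which is assumed larger than such a constant.

Every finitely supported $\zeta$ is a sum of compatible contours. Indeed, the
edges of a plaquette all touch, so the restriction of $\nabla\zeta$ to a
component of $E(\zeta)$ is curl free. Since $d\geq2$, it is the gradient of a
finitely supported function. A site of $\supp\gamma$ has an edge of $\gamma$ on
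both sides along each axis. Hence $\supp\gamma$ lies in the smallest box
containing $E(\gamma)$ and has at most $|\gamma|^d$ sites. Also, the contours of
a function supported in a box are supported in that box. The {\it root} of
$\gamma$ is the lexicographically first site of its support. Two contours with
the same root are incompatible.

At most $C^k$ contours of size $k$ touch a given edge, or have a given site in
their support. With $z(\gamma)=e^{-\beta|\gamma|}$, we may thus assume that for
every edge $e$,
\begin{equation}\label{kp}
\sum_{\gamma\text{ touching }e}z(\gamma)e^{2|\gamma|}\leq\frac1{4d}.
\end{equation}
For a finite set $\cK$ of contours, let $\nu_\cK$ be the law on compatible
subfamilies of $\cK$ with weights proportional to $\prod z(\gamma)$. We identify
a family with its sum, and set
$\nabla_\gamma\varphi(\eta)=\varphi(\eta)-\varphi(\eta-\gamma)$.

\begin{lem}\label{gas}
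(a) $\nu_\cK(\gamma_1,\dots,\gamma_k\in\eta)\leq\prod z(\gamma_i)$ for distinct
$\gamma_i$. Hence, for any set $\cA$ of contours and $\lambda\geq0$, the total
size $X$ of the contours of $\eta$ in $\cA$ satisfies
$$\nu_\cK(e^{\lambda X})\leq\exp\Big(\sum_{\gamma\in\cA}z(\gamma)e^{\lambda|\gamma|}\Big).$$

(b) $\Var_{\nu_\cK}\varphi\leq2\sum_\gamma\nu_\cK(\one_{\gamma\in\eta}(\nabla_\gamma\varphi)^2)$.

(c) Let $F$ be a finite set of edges. Assume that $\cK$ and $\cK'$ contain the
same contours among those within distance $R$ of $F$. Then the laws of the family
of contours touching $F$, under $\nu_\cK$ and $\nu_{\cK'}$, are at total
variation distance at most $|F|e^{-R}$.
\end{lem}

\begin{proof}
Point (a) follows by erasing $\gamma_1,\dots,\gamma_k$. Next, consider the
Bernoulli process in which each contour $\gamma$ independently appears at rate
$z(\gamma)$ and disappears at rate $1$. Accept an appearance only if
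$\gamma\in\cK$ and $\gamma$ is compatible with the accepted contours then
present. The resulting chain is reversible for $\nu_\cK$, and its Dirichlet form
is the sum in (b).

Build two such chains, for $\cK$ and $\cK'$, from one Bernoulli process. Let
$u_t(\gamma)$ be the probability that $\gamma$ is present in exactly one of them.
Writing $\gamma'\not\sim\gamma$ for incompatibility,
$$u_t'(\gamma)\leq-u_t(\gamma)+z(\gamma)\Big[\one_{\gamma\in\cK\triangle\cK'}
+\sum_{\gamma'\not\sim\gamma}u_t(\gamma')\Big].$$
If $\cK=\cK'$, then (\ref{kp}) shows that $\sum|\gamma|u_t(\gamma)$ decays at
least like $e^{-t/2}$, for all initial conditions. So the spectral gap is at
least $1/2$, which is (b).

For (c), take the pair of chains stationary, so that $u'=0$. We may assume
$\cK\neq\cK'$. Let $r(\gamma)$ be the distance from $\gamma$ to the contours of
$\cK\triangle\cK'$, and let
$K=\max_\gamma u(\gamma)e^{r(\gamma)-|\gamma|}/z(\gamma)$. Since
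$r(\gamma)\leq r(\gamma')+|\gamma'|$ when $\gamma'\not\sim\gamma$, (\ref{kp})
gives $K\leq1+K/2$. If $\gamma$ touches $F$, then $r(\gamma)\geq R-|\gamma|$, so
$u(\gamma)\leq2z(\gamma)e^{2|\gamma|-R}$. It remains to sum over these $\gamma$.
\end{proof}

The Potts measure in a box with boundary colour $0$ is $\nu_\cK$, where $\cK$ is
the set of contours supported in the box. Passing to the limit, $\mu$ is carried
by locally finite sums of compatible contours. It satisfies (a), and also (b) for
local $\varphi$. Given the contours outside a finite set $\cK$, those in $\cK$
have law $\nu_{\cK'}$, where $\cK'$ consists of the elements of $\cK$ compatible
with the given contours.

\begin{lem}\label{dec}
Let $L\geq C$, and let $Q_1,\dots,Q_k$ be cubes of side at most $L$ at mutual
distance more than $2L$. Let $\omega\sim\mu$ be independent of the marks. If each
event $F_j$ is determined by $\nabla\omega$ and the marks in $Q_j$, and
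$P[F_j]\leq p$, then $P[\bigcap F_j]\leq(p+e^{-cL})^k$.
\end{lem}

\begin{proof}
Let $A_j$ be the event that a contour of size at least $L/4$ comes within
distance $L$ of $Q_j$. A contour of size $s\geq L/4$ does so for at most $Cs/L$
indices. On $\bigcap_{j\in J}A_j$, the contours involved thus have total size at
least $cL|J|$. Lemma \ref{gas}-(a) gives $P[\bigcap_{j\in J}A_j]\leq e^{-cL|J|}$.

Let $\cK_j$ be the set of contours of size less than $L/4$ within distance $L/2$
of $Q_j$. Condition on the contours outside $\cK_j$ and on the marks outside
$Q_j$. This determines every $A_i$, and every $F_i$ with $i\neq j$. On $A_j^c$,
all contours of size less than $L/4$ within distance $L/5$ of $Q_j$ remain
allowed. By Lemma \ref{gas}-(c), the conditional probability of $F_j$ varies by
at most $CL^de^{-L/5}$ over $A_j^c$. Its average there is at most $p/P[A_j^c]$,
so it is bounded by $p'=p+e^{-cL}$ on $A_j^c$. Conditioning successively,
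$$P\Big[\bigcap F_j\Big]\leq\sum_J
P\Big[\bigcap_{j\in J}A_j\cap\bigcap_{j\notin J}(F_j\setminus A_j)\Big]
\leq\sum_Je^{-cL|J|}p'^{\,k-|J|},$$
and the result follows with a smaller $c$.
\end{proof}

We will also use the finite speed of propagation. A {\it chain} is a sequence of
marks at increasing times, at successively equal or neighbouring sites. It
{\it spans} $r$ if its first and last sites are at distance at least $r$. By
counting paths, there is $v=v(d)\geq1$ such that, for $r\geq vt$, a chain in
$[0,t]$ spanning $r$ starts (or ends) at a given site with probability at most
$e^{-r}$. The dependence of spins on initial spins travels only along chains, and
so does the dependence of gradients on initial gradients.

\section{Coupling with the stationary process}\label{coup}

In this section we admit the following estimate, which is Proposition
\ref{decay} below. If $F\in[0,1]$ is a function of the trajectory in
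$B_l\times[0,l]$ and $\varphi(\eta)=E_\eta[F]$, then for $t\geq2$,
\begin{equation}\label{var}
\Var_\mu(P_t\varphi)\leq C(l+t)^d\exp\big(-c(\log t)^{1+5\delta}\big).
\end{equation}

\begin{prop}\label{coal}
Let $\omega\sim\mu$, let $g$ be deterministic and finitely supported, and let
$b\geq0$. Let $G$ be an event concerning $\omega$ on which
$\Delta(\omega,g)\leq b$. Run the dynamics from $\omega$ and from $\omega+g$ with
the same marks. For $T\geq C$ and every edge $e$,
$$P[G,\text{ the gradients differ at $e$ at time }T]
\leq2e^{\beta b}\exp\big(-c(\log T)^{1+4\delta}\big).$$
\end{prop}

\begin{proof}
Let $K$, and then $\ell_0$, be large integer constants, and let
$\ell_{k+1}=\ell_k\lfloor\sqrt{\ell_k}\rfloor$. Tile space-time by nested
{\it $k$-cubes} of side $\ell_k$. For such a cube $Q$, let $Q^*$ be the
concentric cube of triple side. Given a trajectory, a $0$-cube $Q$ is {\it bad}
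if some edge is broken at some point of $Q^*$. A $(k+1)$-cube $Q$ is bad if $Q^*$
contains two bad $k$-cubes at distance at least $K\ell_k$. Whether a $k$-cube is
bad depends only on the gradient within distance $2\ell_k$ of it.

\step1 Let $p_k$ be the probability that a $k$-cube is bad for the stationary
process. We show that
\begin{equation}\label{pk}
p_k\leq\exp\big(-(\log\ell_k)^{1+4\delta}\big).
\end{equation}
The configuration just after a mark has law $\mu$. Hence
$p_0\leq C\ell_0^{d+1}e^{-\beta}$, and (\ref{pk}) holds for $k=0$ if $\beta$ is
large.

Consider two $k$-cubes at distance at least $K\ell_k$. Suppose first that they
are separated by a time at least $5\ell_k$. By the Markov property and
(\ref{var}), both are bad with probability at most $p_k^2+r_k$, where
$r_k=C\exp(-c(\log\ell_k)^{1+5\delta})$. Otherwise, both events concern one time
interval of length $11\ell_k$, and the cubes are far apart in space. Up to events
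of probability $e^{-c\ell_k}$, they are determined by the gradient at the start
of this interval and by the later marks, in two cubes of side $C\ell_k$. For $K$
large, Lemma \ref{dec} gives the same bound.

Thus $p_{k+1}\leq\ell_k^C(p_k^2+r_k)$. Since $\ell_{k+1}\leq\ell_k^{3/2}$ and
$(3/2)^{1+4\delta}<2$, (\ref{pk}) follows by induction if $\ell_0$ is large.

\step2 A {\it trail} is a sequence of pairs (edge, time), with steps of length at
most $1$, at each of which the edge is broken in at least one of the two
processes. We claim that if a trail starts in a $k$-cube $Q$ and leaves $Q^*$,
then $Q$ is bad for one of the two processes.

This is clear for $k=0$. For a $(k+1)$-cube $Q$, take points of the trail, before
its exit, whose distances to $Q$ are within $1$ of $\ell_{k+1}/4$,
$\ell_{k+1}/2$ and $3\ell_{k+1}/4$. They lie in three $k$-cubes contained in
$Q^*$, at mutual distance at least $K\ell_k$. By induction each is bad for one
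process, so two of them are bad for the same process.

\step3 An edge on which the gradients differ is broken in one of the processes.
A new difference can only be created by a mark at a site where an incident edge
already differs. Going backward in time, a difference at $(e,T)$ thus yields a
trail from $(e,T)$ to time $0$.

Let $k$ be maximal with $\ell_k\leq T/4$, so that $\ell_k\geq(T/4)^{2/3}$. By
Step 2, the $k$-cube containing $(e,T)$ is bad for one of the processes, and this
event only involves positive times. By the Gibbs property, the law of $\omega+g$
restricted to $G$ is at most $e^{\beta b}\mu$. So the probability to be estimated
is at most $(1+e^{\beta b})p_k$.
\end{proof}

\section{The shrinking of a large contour}\label{shrink}

This section contains the central estimate of the paper.

\begin{prop}\label{decay}
The bound (\ref{var}) holds, with constants independent of $\beta$.
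\end{prop}

Let $\cD_x(\varphi)$ be the $\mu$-expectation of the variance of $\varphi$ given
the spins outside $x$. Then $\cD=\sum_x\cD_x$ is the Dirichlet form of the
dynamics. In view of Lemma \ref{gas}-(b), we have to erase a contour by
single-site changes. A first method is a {\it sweep}: to subtract a function $g$,
we subtract it site by site in lexicographic order.

\begin{lem}\label{sweep}
If $g$ is a finite sum of contours of $\eta$, no configuration met while sweeping
$g$ out of $\eta$ has more broken edges than $\eta$. Moreover, for every contour
$\gamma$,
$$\mu\big(\one_{\gamma\in\eta}(\nabla_\gamma\varphi)^2\big)
\leq4|\gamma|^d\sum_{x\in\supp\gamma}\cD_x(\varphi).$$
\end{lem}

\begin{proof}
An intermediate configuration is $\eta-g\one_D$, where $D$ meets each line
parallel to an axis in an initial segment. On such a line, only the edge
$\{x,x+e_i\}$ with $x\in D$ and $x+e_i\notin D$ can be newly broken, and only if
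$g(x)\neq0$. In that case an earlier edge of $g$ on the same line has been
erased. This proves the first claim.

For the second one, apply the Cauchy--Schwarz inequality along the sweep of
$\gamma$. Let $\xi,\xi'$ be the configurations before and after the step at $x$.
The map $\eta\mapsto\xi$ is injective, and both $\xi$ and $\xi'$ have Gibbs
weight at least that of $\eta$. So this step contributes at most
$4\cD_x(\varphi)$.
\end{proof}

Summing this bound over contours of size $n$ costs $e^{Cn}$. To do better we must
not lose the entropy of the surface of the contour, and this is why we move it
rigidly.

Let $m$ be a large integer, and set
$$n=m^{5d},\qquad M=n/m,\qquad M_0=n/m^2.$$
A contour is {\it small} if its size is less than $m$, and {\it large} otherwise.
Let $B$ be a lattice cube of side at most $n^3$. Let $\cS$ be a set of small
contours within distance $3m$ of $B$, containing all small contours within
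distance $m+1$ of $B$. A {\it skeleton} is a function $\xi$ supported in $B$. Its
weight is
$$W(\xi)=e^{-\beta|\xi|-U(\xi)},\qquad
U(\xi)=-\log\nu_\cS(\text{no contour touches }E(\xi)).$$
Let $\cC$ be the set of skeletons $\zeta$ with $|\zeta|\leq n$ whose contours are
all large. It contains $0$. Edges $e\in E(\xi)$ and $e'\in E(\zeta)$ are
{\it twins} if $e'-e\in\zz^d$ and this translation maps $\nabla\xi$ on the
$2m$-neighbourhood of $e$ to $\nabla\zeta$ on that of $e'$.

\begin{lem}\label{twin}
If $|\zeta|\leq n$ and all but $k$ edges of $E(\xi)$ have distinct twins in
$E(\zeta)$, then $U(\xi)\leq U(\zeta)+k+1$.
\end{lem}

\begin{proof}
For $e\in E(\xi)$, let $\cS(e,\xi)$ be the set of contours of $\cS$ which touch
no edge of $E(\xi)$ lexicographically before $e$. By successive conditioning,
$U(\xi)=\sum_eu(e,\xi)$, where
$$u(e,\xi)=-\log\nu_{\cS(e,\xi)}(\text{no contour touches }e)\in[0,\log2].$$
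If $e$ and $e'$ are twins, then $\cS(e,\xi)$ and $\cS(e',\zeta)$ agree, up to
translation, on the contours within distance $m$ of $e$ and $e'$. Lemma
\ref{gas}-(c) gives $|u(e,\xi)-u(e',\zeta)|\leq2e^{-m}$, and $2ne^{-m}\leq1$.
\end{proof}

\begin{lem}\label{squeeze}
There is a map $S:\cC\setminus\{0\}\to\cC$ with the following properties.

(a) $|S\zeta|<|\zeta|$, and $\sum_{\zeta:S\zeta=\zeta'}W(\zeta)\leq W(\zeta')$
for every $\zeta'\neq0$.

(b) Each $\zeta$ is joined to $S\zeta$ by a path of at most $n^C$ skeletons, with
single-site steps. Each skeleton $\xi$ of this path has at most $CM$ contours and
satisfies $W(\zeta)\leq e^{C\beta M}W(\xi)$. A given skeleton lies on the paths
of at most $n^{CM}$ elements $\zeta$.
\end{lem}

\begin{proof}
If $|\zeta|<M$, set $S\zeta=0$ and use a sweep. There are at most $n^{CM}$ such
$\zeta$, and the skeletons of their paths have fewer than $M$ broken edges, so
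(b) holds for them. Assume from now on that $|\zeta|\geq M$.

\step1 We choose a slab. A value $s\in\frac12\zz$ is {\it heavy} in direction $i$
if more than $M_0$ edges of $\zeta$ have their $i$-th coordinate within $4m$ of
$s$. In each direction there are at most $h=17m^3$ heavy values, and
$h^d\leq M_0$.

An edge of $\zeta$ is {\it $i$-good} if its $i$-th coordinate is not heavy and,
in case it is parallel to $e_i$, all its other coordinates are heavy. An edge
having some coordinate which is not heavy is $i$-good for some $i$. So we may fix
$i$ such that at least $|\zeta|/(2d)$ edges are $i$-good.

Order the edges of $\zeta$ by their $i$-th coordinate, and split them into
consecutive groups of between $M$ and $2M$ edges. Some group contains at least
$M/(2d)$ good edges. Let $s\leq s'$ be the extreme $i$-th coordinates of these
good edges. Let $\Sigma$ be the set of edges of $\zeta$ with $i$-th coordinate in
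$[s-4m,s'+4m]$. As $s$ and $s'$ are not heavy,
$|\Sigma|\leq2M+2M_0\leq3M$.

A component of $\Sigma$ is either a whole contour of $\zeta$, hence large, or
contains an edge within distance $1$ of an end of the slab. So $\Sigma$ has at
most $3M/m+2M_0=5M_0$ components. The number of possibilities for $i,s,s'$,
$\Sigma$ and the values of $\nabla\zeta$ on $\Sigma$ is therefore at most
\begin{equation}\label{count}
n^{CM_0}C^M\leq e^{CM}.
\end{equation}

\step2 We delete the slab. Put $r=\lfloor s\rfloor$ and
$k_*=\lfloor s'\rfloor-r$. For $0\leq k\leq k_*$, define the skeleton
$$\zeta_k(x)=\zeta(x)\ \text{ if }x_i\leq r,\qquad
\zeta_k(x)=\zeta(x+ke_i)\ \text{ if }x_i>r.$$
Let $\Pi$ be the hyperplane $\{x_i=r+\frac12\}$. The edges of $\zeta$ with $i$-th
coordinate in $[r+\frac12,r+k+\frac12]$ are deleted, and the others are kept or
translated. New broken edges lie on $\Pi$. There is at most one on each line
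parallel to $e_i$, and only if an edge of this line was deleted. Hence
$|\zeta_k|\leq|\zeta|$, and $\zeta_k$ has at most $3M$ edges within distance
$3m+3$ of $\Pi$.

When $k=k_*$, all but $M_0$ of the good edges of our group are deleted. Those
parallel to $e_i$ lie on at most $h^{d-1}$ lines. Thus
$$|\zeta|-|\zeta_{k_*}|\geq\frac M{2d}-M_0-h^{d-1}\geq\frac M{3d}.$$
A small contour of $\zeta_{k_*}$ is not a translate of a contour of $\zeta$, so
it lies within distance $m$ of $\Pi$. Let $S\zeta$ be $\zeta_{k_*}$ with its
small contours erased.

The edges of $S\zeta$ at distance more than $3m+2$ from $\Pi$ have distinct twins
in $\zeta$. By Lemma \ref{twin},
$$W(\zeta)\leq W(S\zeta)\exp\Big(-\frac{\beta M}{3d}+3M+1\Big).$$
Moreover $\zeta$ is determined by $S\zeta$ and the data counted in
(\ref{count}). This proves (a) for $\beta$ large.

\step3 We build the path. To go from $\zeta_k$ to $\zeta_{k+1}$, we change the
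sites of $B$ one at a time, in increasing order of $\langle u,x\rangle$, for a
suitable unit vector $u$.

To choose $u$, first take it uniformly at random. A.s.\ there are no ties. For
two edges $e\neq e'$, the probability that $|\langle u,e-e'\rangle|\leq Cm$ is at
most $C'm/|e-e'|$. The sum of $1/|e-e'|$ over $n$ distinct edges $e'$ is at most
$Cn^{1-1/d}$. So the expected number of such pairs in $E(\zeta_k)$ is at most
$n+Cmn^{2-1/d}\leq M^2$. We may thus fix $u$ such that each hyperplane orthogonal
to $u$ has at most $M$ edges of $\zeta_k$ within distance $3m+3$.

After reaching $\zeta_{k_*}$, we sweep out its small contours. The whole path has
at most $n^C$ steps.

\step4 We check (b). Let $\xi$ lie on the path between $\zeta_k$ and
$\zeta_{k+1}$. It equals $\zeta_{k+1}$ on a half-space $D$ and $\zeta_k$ outside.
Let $E_0$ be the set of edges of $\xi$ at distance more than $3m+2$ from both
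$\Pi$ and $\partial D$. For $e\in E_0$, set $\tau e=e$ if $e$ is below $\Pi$. If
$e$ is above $\Pi$, set $\tau e=e+(k+1)e_i$ when $e\in D$, and $\tau e=e+ke_i$
otherwise. Then $\tau$ is injective, and $\tau e$ is a twin of $e$ in $\zeta$.

Since $\xi(x)\in\{\zeta_k(x),\zeta_k(x+e_i)\}$, every edge of $\xi$ touches an
edge of $\zeta_k$. An edge of $\zeta$ outside $\tau E_0$ either belongs to
$\Sigma$, or corresponds to an edge of $\zeta_k$ within distance $3m+3$ of
$\partial D$. Steps 2 and 3 thus give
\begin{equation}\label{close}
|E(\xi)\setminus E_0|\leq CM,\qquad|E(\zeta)\setminus\tau E_0|\leq CM.
\end{equation}
The same holds during the final sweep, with $k=k_*$ and $D=\emptyset$. Indeed,
the sweep only acts within distance $m$ of $\Pi$, and does not increase the
number of broken edges.

By (\ref{close}) and Lemma \ref{twin}, $W(\zeta)\leq e^{C\beta M}W(\xi)$. A
contour of $\xi$ containing an edge of $E_0$ is large, because the contour of the
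twin edge is large. So $\xi$ has at most $|\xi|/m+CM\leq C'M$ contours.

Finally, $\zeta$ is determined by $\xi$, by the rule defining $\tau$, and by the
two sets in (\ref{close}) together with the values of $\nabla\zeta$ on the second
one. Half-spaces have at most $n^C$ different traces on the edges meeting $B$.
This leaves at most $n^{CM}$ possibilities.
\end{proof}

We now put the small contours back. Let $\nu=\nu_\cK$, where $\cK$ is the union
of $\cS$ and of the set of large contours supported in $B$. Let $\Gamma(\eta)$ be
the sum of the large contours of $\eta$, and set
$$\Psi(\eta)=\sum_{\gamma\in\eta,\ \gamma\in\cS}(\nabla_\gamma\varphi(\eta))^2
+\sum_{x\in B}\sum_{j\in\zz_q}(\varphi(\eta+j\one_x)-\varphi(\eta))^2.$$

\begin{lem}\label{local}
For every function $\varphi$,
$$\sum_{\gamma\in\cK\setminus\cS}
\nu\big(\one_{\gamma\in\eta}\one_{|\Gamma|\leq n}(\nabla_\gamma\varphi)^2\big)
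\leq e^{C\beta M\log n}\,\nu(\Psi).$$
\end{lem}

\begin{proof}
For a skeleton $\xi$, let $\nu_\xi$ be the measure $\nu_{\cS'}$, where $\cS'$ is
the set of contours of $\cS$ not touching $E(\xi)$. Let $\bar\varphi(\xi)$ and
$\bar\Psi(\xi)$ be the $\nu_\xi$-averages of $\varphi(\xi+\cdot)$ and
$\Psi(\xi+\cdot)$. For $\chi$ in the support of $\nu_\xi$,
\begin{equation}\label{wt}
W(\xi)\nu_\xi(\chi)=Z\,\nu(\xi+\chi).
\end{equation}
Here $Z$ is the total weight of the skeletons having only large contours. We have
$1\leq Z\leq2$, because $\sum_{\gamma\in\cK\setminus\cS}z(\gamma)\leq n^Ce^{-m}
\leq1/2$. By Lemma \ref{gas}-(b), the $\nu_\xi$-variance of $\varphi(\xi+\cdot)$
is at most $2\bar\Psi(\xi)$.

\step1 Let two skeletons $\xi$ and $\xi'$ differ only at $x$. Let $G$ be the
event that no contour of $\chi$ touches an edge at $x$. By (\ref{kp}), $G$ has
probability at least $1/2$ under $\nu_\xi$ and under $\nu_{\xi'}$. Moreover
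$\nu_\xi(\cdot|G)=\nu_{\xi'}(\cdot|G)$. Conditioning on $G$ moves a mean by at
most the square root of twice the variance. Hence
$$(\bar\varphi(\xi)-\bar\varphi(\xi'))^2\leq C(\bar\Psi(\xi)+\bar\Psi(\xi')).$$

\step2 Each $\zeta\in\cC$ is sent to $0$ by at most $n$ iterations of $S$. We use
the Cauchy--Schwarz inequality and Lemma \ref{squeeze}-(a), and then Step 1 and
Lemma \ref{squeeze}-(b):
\begin{align*}
\sum_{\zeta\in\cC}W(\zeta)(\bar\varphi(\zeta)-\bar\varphi(0))^2
&\leq n^2\sum_{\zeta\in\cC\setminus\{0\}}W(\zeta)(\bar\varphi(\zeta)-\bar\varphi(S\zeta))^2\\
&\leq e^{C\beta M\log n}\sum_\xi W(\xi)\bar\Psi(\xi).
\end{align*}
The last sum is over skeletons with at most $CM$ contours. A configuration has at
most $n^C$ contours, so it can be written as $\xi+\chi$ for at most $n^{CM}$ such
skeletons. By (\ref{wt}), this sum is at most $2n^{CM}\nu(\Psi)$. Adding the
variances given $\Gamma$, we get
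\begin{equation}\label{lv}
\nu\big(\one_{|\Gamma|\leq n}(\varphi-\bar\varphi(0))^2\big)
\leq e^{C\beta M\log n}\nu(\Psi).
\end{equation}

\step3 Bound $(\nabla_\gamma\varphi(\eta))^2$ by
$2(\varphi(\eta)-\bar\varphi(0))^2+2(\varphi(\eta-\gamma)-\bar\varphi(0))^2$. On
$\{|\Gamma|\leq n\}$ there are at most $n$ large contours, and
$\nu(\eta)=z(\gamma)\nu(\eta-\gamma)$ when $\gamma\in\eta$. So the sum in the
statement is at most $2n+1$ times the left side of (\ref{lv}).
\end{proof}

\begin{proof} {\bf of Proposition \ref{decay}.}
Let $o_x$ be the oscillation of $\varphi$ in the spin at $x$, and let
$\|\varphi\|_*^2=\sum_xo_x^2$. Then
$(\nabla_\gamma\varphi)^2\leq|\gamma|^d\sum_{x\in\supp\gamma}o_x^2$. We first
take $\varphi$ local and bound the sum in Lemma \ref{gas}-(b), for the measure
$\mu$.

\step1 For any $n\geq1$, the contours of size more than $n$ contribute at most
$e^{-\beta n/2}\|\varphi\|_*^2$, by Lemma \ref{gas}-(a). The others contribute at
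most $e^{Cn}\cD(\varphi)$, by Lemma \ref{sweep}.

\step2 Now let $n=m^{5d}$ as above. Small contours contribute at most
$e^{Cm}\cD(\varphi)$. Consider the large contours of size at most $n$ with root
$y$. Let $G_y$ be the event that the large contours meeting $y+B_{4n^2}$ have
total size at most $n$. Lemma \ref{gas}-(a) with $\lambda=\beta/2$ gives
$\mu(G_y^c)\leq2e^{-\beta n/2}$. At most one contour of $\eta$ has root $y$, so
the events $G_y^c$ contribute at most $n^Ce^{-\beta n/2}\|\varphi\|_*^2$ in
total.

Call a cube $B$ {\it free} if every large contour of $\eta$ within distance $3m$
of $B$ is supported in $B$. On $G_y$, one of the cubes $y+B_{3rn}$,
$1\leq r\leq n$, is free. Indeed, each of the at most $n/m$ large contours
involved can spoil only one of them.

For each such cube $B$, condition on all contours except the large ones supported
in $B$ and the small ones within distance $3m$ of $B$. This determines whether
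$B$ is free. If it is, the conditional law is a measure $\nu$ as in Lemma
\ref{local}, and $|\Gamma|\leq n$ on $G_y$. We apply that lemma and integrate. By
Lemma \ref{sweep}, and since single-site conditional probabilities are at least
$e^{-2d\beta}/q$, the integral of $\nu(\Psi)$ is at most
$e^{C(m+\beta)}\sum_{x\in y+B_{5n^2}}\cD_x(\varphi)$. After summing over $r$ and
$y$, the events $G_y$ contribute at most $e^{C\beta M\log n}\cD(\varphi)$.

\step3 We have $M\log n\leq Cn^{1-5\delta}$, and any integer can be rounded up to
an admissible $m^{5d}$ at the cost of a constant factor. So for all $n\geq1$,
$$\Var_\mu\varphi\leq\exp\big(C\min(n,\beta n^{1-5\delta})\big)\cD(\varphi)
+e^{-\beta n/3}\|\varphi\|_*^2.$$
Let $\alpha=1/(1+5\delta)$. The minimum is at most
$n^{1-\alpha}(\beta n^{1-5\delta})^\alpha=(\beta n)^\alpha$. Given $b\geq1$, take
$n=\lceil3b/\beta\rceil$. Then either $n=1$ or $\beta n\leq6b$. In both cases,
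\begin{equation}\label{weak}
\Var_\mu\varphi\leq e^{Cb^\alpha}\cD(\varphi)+e^{-b}\|\varphi\|_*^2,
\end{equation}
uniformly in $\beta$. Approximating $\varphi$ by $\varphi(\eta\one_{B_l})$
extends this to continuous functions with $\|\varphi\|_*<\infty$.

\step4 Let $\varphi$ be as in (\ref{var}). By the finite speed of propagation,
$P_s\varphi$ is continuous and $\|P_s\varphi\|_*^2\leq C(l+t)^d$ for $s\leq t$.
The derivative of $\Var_\mu(P_s\varphi)$ is $-2\cD(P_s\varphi)$. So (\ref{weak})
gives
$$\Var_\mu(P_t\varphi)\leq\exp(-2te^{-Cb^\alpha})+C(l+t)^de^{-b}.$$
For $t$ large, choose $b=c(\log t)^{1/\alpha}$ such that
$e^{Cb^\alpha}\leq\sqrt t$. For bounded $t$ there is nothing to prove.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{concl}

Point (b) is contained in Proposition \ref{decay}. Point (c) follows from (a),
applied with $\sigma\equiv0$ and a stationary process indexed by $\rr$, by the
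Borel--Cantelli lemma. It remains to prove (a). We view $\sigma$ as a
modification of $\omega$ by infinitely many defects, and remove them scale by
scale.

\step1 A {\it defect} is a contour with a sign. Let $S_0$ consist of the contours
of $\omega$ with the sign $-$ and of those of $\sigma$ with the sign $+$. For a
set $A$ of defects, let $\omega^A$ be $\omega$ plus their signed sum. Thus
$\omega^\emptyset=\omega$ and $\omega^{S_0}=\sigma$. We write $A\cap Q$ for the
defects of $A$ rooted in $Q$.

Fix an integer $p$ with $p^\delta\geq2$, then a large integer $L_0$, and let
$L_{k+1}=L_k^p$. In this section, $k$-cubes are nested cubes of side $L_k$ tiling
$\zz^d$. Choose $C_0\geq1$, depending on $L_0$, such that
$\sum e^{-C_0|\gamma|}\leq1/4$, the sum being over contours rooted in a given
$0$-cube.

A negative defect has cost $C_0|\gamma|$, and a positive one has cost
$(C_0+\beta)|\gamma|$. If $A$ is rooted in a $0$-cube, $\kappa_0(A)$ is its total
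cost. If $A$ is rooted in a $(k+1)$-cube, we set
$$\kappa_{k+1}(A)=\sum_{Q:\,A\cap Q\neq\emptyset}\big(\kappa_k(A\cap Q)+\lambda_k\big),
\qquad\lambda_k=1+d\log L_{k+1},$$
where $Q$ runs over $k$-cubes. We have $\sum_{A\neq\emptyset}e^{-\kappa_k(A)}\leq1$,
the sum being over all sets of defects rooted in a given $k$-cube. This follows
by induction, since $e^{1/2}-1\leq1$ and
$(1+e^{-\lambda_k})^{L_{k+1}^d}-1\leq1$. Hence at most $1+e^n$ such sets satisfy
$\kappa_k(A)\leq n$.

\step2 Given $S_k$, we define $S_{k+1}\subset S_k$. Write
$$L=L_{k+1},\qquad n=(\log L)^{1+3\delta},\qquad R=\sqrt L,\qquad T_k=R/(20v).$$
For a $(k+1)$-cube $Q$, let $Y(Q)=\kappa_{k+1}(S_k\cap Q)$, and let $Q^r$ be the
$rL$-neighbourhood of $Q$. We say that $Q$ is {\it clear} if none of the
following occurs.
\begin{itemize}
\item[(i)] $Y(Q')>n$ for one of the $3^d$ cubes $Q'\subset Q^1$.
\item[(ii)] A contour of $\omega$ or $\sigma$ of size more than $n$ meets $Q^2$.
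\item[(iii)] A chain in $Q^2\times[0,T_k]$ spans $R/20$.
\item[(iv)] There is a set $A$ of defects rooted in $Q^1$, with
$\kappa_{k+1}(A\cap Q')\leq n$ for each $Q'\subset Q^1$, whose negative elements
are contours of $\omega$, and such that the processes started from $\omega^A$ and
$\omega$ have different gradients at time $T_k$.
\end{itemize}
Join two defects of $S_k$ when their roots are within distance $R$. We obtain
$S_{k+1}$ by removing every component which has a root in a clear cube.

We claim that the processes started from $\omega^{S_k}$ and $\omega^{S_{k+1}}$
coincide from time $T_k$ on. Let $A$ be a removed component, with a root in the
clear cube $Q$. By (i), at most $3^dn$ defects are rooted in $Q^1$, and they have
size at most $n$. So $A$ stays within distance $3^dnR<L/2$ of $Q$. By (ii), no
other defect of $S_k$ has an edge within distance $R/3$ of the roots of $A$. In
that region, $\nabla\omega^{S_k}=\nabla\omega^A$ and
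$\nabla\omega^{S_{k+1}}=\nabla\omega$. By (iii), these two identities persist up
to time $T_k$ within distance $R/4$ of the roots of $A$. By (iv), our two
processes thus have equal gradients there at time $T_k$.

By (iii) again, up to time $T_k$ their spins can differ only within distance
$R/10$ of the roots of the removed components. At time $T_k$, their difference
therefore has zero gradient everywhere. It vanishes at some site, since these
neighbourhoods are finite and far apart. So it is zero, which proves the claim.

\step3 Let $\theta_k=a2^{-k-1}$. We prove by induction that for every finite
family $I$ of $k$-cubes,
\begin{equation}\label{ind}
E\Big[\prod_{Q\in I}\one_{S_k\cap Q\neq\emptyset}\,e^{\theta_k\kappa_k(S_k\cap Q)}\Big]
\leq L_{k+1}^{-3d|I|}.
\end{equation}
For $k=0$, sum over the possible sets $S_0\cap Q$, using Lemma \ref{gas}-(a) and
the sparseness of $\sigma$. The left side is at most $(e^s-1)^{|I|}$, where
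$$s=2\sum_{\gamma\text{ rooted in a $0$-cube}}e^{(C_0-a\beta/2)|\gamma|}.$$
Once $L_0$ is fixed, $s$ tends to $0$ as $\beta\to\infty$. This determines
$\beta_0$. The constants below do not depend on $L_0$.

Assume (\ref{ind}) at level $k$, and use the notation of Step 2. Expanding the
product over the $k$-cubes, we get for any family $J$ of $(k+1)$-cubes
\begin{equation}\label{mom}
E\Big[\prod_{Q\in J}e^{\theta_kY(Q)}\Big]
\leq(1+L^{-3d}e^{\lambda_k})^{L^d|J|}\leq2^{|J|}.
\end{equation}
Now let the cubes of $J$ be at mutual distance more than $20L$. We bound the
probability that they all fail to be clear for the same reason.

By (\ref{mom}), (i) occurs for all of them with probability at most
$(Ce^{-\theta_kn})^{|J|}$.

If (ii) occurs for all of them, the contours involved have total size at least
$cn|J|$. Indeed, a contour meeting $j$ of the sets $Q^2$ has size at least
$c(j-1)L$. The moment bound of Lemma \ref{gas}-(a) with $\lambda=1$, and its
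analogue for $\sigma$, bound the probability by $(Ce^{-cn})^{|J|}$.

The union of (iii) and (iv) is determined by $\nabla\omega$ and the marks in
$Q^2$. There are at most $(1+e^n)^{3^d}$ sets $A$ in (iv). If the negative
elements of $A$ are contours of $\omega$, passing from $\omega$ to $\omega^A$
adds at most $3^dn/\beta$ broken edges. If (iii) fails, differences stay in
$Q^2$. By Proposition \ref{coal}, this union has probability at most
$$L^Ce^{-R/20}+L^Ce^{Cn}\exp\big(-c(\log L)^{1+4\delta}\big)\leq e^{-n}$$
for $L_0$ large. By Lemma \ref{dec}, it occurs for all cubes of $J$ with
probability at most $(2e^{-n})^{|J|}$.

If no cube of a family $I$ is clear, then at least $c|I|$ of them are at mutual
distance more than $20L$ and fail for the same one of these three reasons. This
has probability at most $(Ce^{-c\theta_kn})^{|I|}$. A clear cube contains no root
of $S_{k+1}$, and $\kappa_{k+1}(S_{k+1}\cap Q)\leq Y(Q)$. By the Cauchy--Schwarz
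inequality and (\ref{mom}), the left side of (\ref{ind}) at level $k+1$ is at
most $(Ce^{-c\theta_kn})^{|I|}$.

Since $(\log L_{k+1})^\delta\geq2^{k+1}$, we have
$\theta_kn\geq a(\log L_{k+1})^{1+2\delta}$. For $L_0$ large this gives
(\ref{ind}) at level $k+1$. It also gives, for every $(k+1)$-cube $Q$,
\begin{equation}\label{rare}
P[S_{k+1}\cap Q\neq\emptyset]\leq C\exp\big(-c(\log L_{k+1})^{1+2\delta}\big).
\end{equation}

\step4 Let $T_k\leq t<T_{k+1}$. By Step 2, $\sigma_t$ is also the state at time
$t$ of the process started from $\omega^{S_{k+1}}$. So
$\sigma_t(x)\neq\omega_t(x)$ requires one of three events: a chain in $[0,t]$
spanning $vt$ ends at $x$; a defect of size at least $t$ has its support within
distance $vt+1$ of $x$; or a defect of $S_{k+1}$ is rooted within distance
$L_{k+2}$ of $x$.

The first two have probability at most $Ce^{-t}$. Since
$t\leq L_{k+2}=L_{k+1}^p$, (\ref{rare}) bounds the probability of the third by
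$C\exp(-c(\log t)^{1+2\delta})$. This proves (a) for $t\geq T_0$. Smaller times
are covered by enlarging $C$. \hfill$\square$

\section{The dynamics on a torus}\label{torus}

Let $\pi_N$ be the Potts measure on $(\zz/N\zz)^d$. At low temperature, the
mixing time from the worst initial condition is at least exponential in $N$. A
symmetric choice of the initial condition removes this obstruction.

\begin{prop}
Let $\beta$ be large, and start the dynamics on the torus from a uniformly chosen
constant configuration. For $2\leq t\leq\sqrt N$, its law at time $t$ is within
$CN^d\varepsilon(t)$ of $\pi_N$ in total variation. In particular, this distance
is at most $C/N$ from time $\exp(C(\log N)^{1/(1+\delta)})=N^{o(1)}$ on.
\end{prop}

\begin{proof}
We may assume $N$ large. Let $\omega^N\sim\pi_N$. A component of broken edges
with fewer than $N/10$ edges lifts to $\zz^d$ and defines a contour. Erasing all
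the other components at once, the Peierls argument shows that they are absent
with probability at least $1-Ce^{-N}$. On that event, $\omega^N=j+\chi$, where
$\chi$ is the sum of the contours and $j$ is uniform and independent of $\chi$.

Start a second process from the constant $j$, with the same marks. The dynamics
commutes with shifts of the colours, so we may take $j=0$.

Fix a site $x$. Under both $\mu$ and the law of $\chi$, with probability at least
$1-e^{-cN}$, no contour of size at least $N/100$ comes within distance $N/4$ of
$x$ or has its support meeting $x+B_{N/100}$. We condition as in the proof of
Lemma \ref{dec} and apply Lemma \ref{gas}-(c). This shows that on $x+B_{N/100}$,
the law of $\chi$ is within $e^{-cN}$ of $\mu$.

As $t\leq\sqrt N$, the finite speed of propagation and Theorem \ref{main}-(a)
show that the two processes differ at $(x,t)$ with probability at most
$C\varepsilon(t)+Ce^{-cN}$. We sum over $x$. The last assertion follows because
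the distance to $\pi_N$ does not increase with time.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bgl} T. Bergamaschi, R. Gheissari, Y. Liu, Rapid mixing for Gibbs states
within a logical sector: a dynamical view of self-correcting quantum memories,
preprint, 2025.
\bibitem{bf} X. Bressaud, N. Fournier, On the invariant distribution of a
one-dimensional avalanche process, arXiv:math/0703750.
\bibitem{cm} P. Caputo, F. Martinelli, Phase ordering after a deep quench: the
stochastic Ising and hard core gas models on a tree, {\it Probab. Theory Related
Fields} 136, 2006.
\bibitem{dob} R. L. Dobrushin, Gibbs state describing coexistence of phases for a
three-dimensional Ising model, {\it Theory Probab. Appl.} 17, 1972.
\bibitem{ffg} R. Fern\'andez, P. A. Ferrari, N. L. Garcia, Loss network
representation of Peierls contours, {\it Ann. Probab.} 29, 2001.
\bibitem{fss} L. R. Fontes, R. H. Schonmann, V. Sidoravicius, Stretched
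exponential fixation in stochastic Ising models at zero temperature, {\it Comm.
Math. Phys.} 228, 2002.
\bibitem{gacs} P. G\'acs, Reliable cellular automata with self-organization,
{\it J. Stat. Phys.} 103, 2001.
\bibitem{gsi} R. Gheissari, A. Sinclair, Low-temperature Ising dynamics with
random initializations, {\it Ann. Appl. Probab.} 33, 2023.
\bibitem{gs} R. Gheissari, A. Sly, Rapid phase ordering of Ising dynamics on
$\zz^2$, preprint.
\bibitem{gss} R. Gheissari, A. Sly, Y. Sohn, Rapid phase ordering for Ising and
Potts dynamics on random regular graphs, preprint, 2025.
\bibitem{hpr} T. Helmuth, W. Perkins, G. Regts, Algorithmic Pirogov--Sinai
theory, {\it Probab. Theory Related Fields} 176, 2020.
\bibitem{hf} D. A. Huse, D. S. Fisher, Dynamics of droplet fluctuations in pure
and random Ising systems, {\it Phys. Rev. B} 35, 1987.
\bibitem{jstv} M. Jerrum, J.-B. Son, P. Tetali, E. Vigoda, Elementary bounds on
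Poincar\'e and log-Sobolev constants for decomposable Markov chains, {\it Ann.
Appl. Probab.} 14, 2004.
\bibitem{lig} T. M. Liggett, {\it Interacting particle systems}, Springer, 1985.
\bibitem{lmst} E. Lubetzky, F. Martinelli, A. Sly, F. L. Toninelli,
Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary
up to criticality, {\it J. Eur. Math. Soc.} 15, 2013.
\bibitem{mar} F. Martinelli, Lectures on Glauber dynamics for discrete spin
models, Lecture Notes in Math. 1717, Springer, 1999.
\bibitem{rw} M. R\"ockner, F.-Y. Wang, Weak Poincar\'e inequalities and
$L^2$-convergence rates of Markov semigroups, {\it J. Funct. Anal.} 185, 2001.
\bibitem{sug} N. Sugimine, A lower bound on the spectral gap of the 3-dimensional
stochastic Ising models, {\it J. Math. Kyoto Univ.} 42, 2002.
\end{thebibliography}
\end{document}
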